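# Surgical contractions of the Chern–Ricci flow with arbitrary torsion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tô proved that the Chern–Ricci flow performs a canonical surgical contraction when its limiting class is pulled back from the blow-down. This hypothesis restricts the torsion and fails for general initial metrics. We remove it in all dimensions, identify the Gromov–Hausdorff limit with the metric completion, and prove Hölder estimates that are uniform across the singular time. On a compact complex surface with any Hermitian metric, we run the flow through all successive blow-downs.

## 1. Introduction

Let $(X,\omega_0)$ be a compact connected Hermitian manifold of dimension $n\ge2$. Put $dd^c=\sqrt{-1}\partial\bar\partial$, $\mathrm{Ric}(\omega)=-dd^c\log\omega^n$ and $\alpha_t=\omega_0-t\,\mathrm{Ric}(\omega_0)$. The Chern–Ricci flow $\dot\omega_t=-\mathrm{Ric}(\omega_t)$ is equivalent to
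$$\dot\Phi=\log\frac{\omega_t^n}{\omega_0^n},\qquad \omega_t=\alpha_t+dd^c\Phi_t>0,\qquad \Phi_0=0.\tag{1}$$

### Previous results

Tosatti and Weinkove [TW13, TW15] made the following conjecture for Gauduchon metrics on surfaces. At a finite non-collapsing singular time $T$, the flow blows down $(-1)$-curves and continues uniquely on the new surface, with Gromov–Hausdorff convergence globally and smooth convergence away from the curves.

Let $\pi:X\to Y$ be the blow-down. They proved smooth convergence away from the curves. They obtained a diameter bound and Gromov–Hausdorff convergence as $t\to T^-$ under the extra condition
$$\alpha_T+dd^cf=\pi^*\omega_Y\quad\text{for some } f\in C^\infty(X)\text{ and some Hermitian metric }\omega_Y.\tag{$*$}$$
Assuming $(*)$, Tô [Tô, §4] continued the flow on $Y$ and proved Gromov–Hausdorff convergence as $t\to T^+$, in any dimension. Nie [N] independently obtained the continuation on surfaces. Condition $(*)$ forces $d\omega_0=\pi^*d\omega_Y$, which fails in general [TW13].

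More recently, Dang [Da] proved smooth convergence on a Zariski open set under volume hypotheses, and constructed weak flows with semipositive reference forms. Sun [Su] proved Gromov–Hausdorff convergence at infinite time on minimal surfaces of general type, where the normalized torsion decays exponentially. For Kähler metrics, the contraction theorem is due to Song and Weinkove [SW]; see [LZ, JS] for general finite-time Kähler singularities. To my knowledge, the diameter bound at a blow-down was open without $(*)$, even on Gauduchon surfaces.

### Notation

For each prime divisor $\Gamma$, fix a defining section $s_\Gamma$ and a metric on $\mathcal O(\Gamma)$ with $|s_\Gamma|\le1$. Put $\ell_\Gamma=\log|s_\Gamma|^2$. The curvature form $R_\Gamma$ equals $-dd^c\ell_\Gamma$ off $\Gamma$. Extend $\ell$ and $R$ linearly to $\mathbb R$-divisors.

Let $\theta$ be a smooth real $(1,1)$-form, not necessarily closed. Write $\{\theta\}>0$ if $\theta+dd^cf>0$ for some smooth $f$. Call $\theta$ *big* if $\theta+dd^c\psi\ge\delta\omega_0$ for some quasi-plurisubharmonic (quasi-psh) $\psi$ and some $\delta>0$.

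Consider a tower $X=X_0\to X_1\to\dots\to X_k$, where each map is the blow-up of finitely many points of a manifold, and times $0=T_0<T_1<\dots<T_{k+1}\le\infty$. Let $p_i:X\to X_i$ be the composite map. Its exceptional set $Z_i$ is a simple normal crossing divisor, and $\Sigma_i=p_i(Z_i)$ is finite. Let $F_i$ be the total transform on $X$ of the exceptional divisor of $X_{i-1}\to X_i$. Set
$$N_t=(n-1)\sum_{j=1}^k(t-T_j)_+F_j,\qquad \theta_t=\alpha_t-R_{N_t}.$$

**Definition.** The flow *performs these contractions* if the following four statements hold.

1. There is a unique solution $\Phi$ of (1) that is smooth on $[0,T_{i+1})\times(X\setminus Z_i)$ for every $i$ and for which $\varphi_t:=\Phi_t-\ell_{N_t}$ is bounded, locally uniformly in $t\in[0,T_{k+1})$.
2. For $t\in[T_i,T_{i+1})$, let $d_t$ be the length distance of $(X\setminus Z_i,\omega_t)$. For each $S<T_{k+1}$ there are $C,\gamma>0$ such that
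$$\|\varphi_t\|_{C^\gamma(X)}\le C,\qquad d_t\le C\,d_0^{\gamma}\qquad(0\le t\le S).$$
In particular, $d_t$ extends continuously to $X\times X$ and the diameters are bounded.
3. For $t\in[T_i,T_{i+1})$, $d_t$ descends to a distance on $X_i$ inducing the manifold topology. Thus $(X_i,d_t)$ is the metric completion of $(X_i\setminus\Sigma_i,\omega_t)$.
4. The map $t\mapsto d_t\in C^0(X\times X)$ is continuous on $[0,T_{k+1})$. In particular, the flow converges to $(X_i,d_{T_i})$ in the Gromov–Hausdorff sense from both sides of each $T_i$, $1\le i\le k$.

### New results

**Theorem A.** Let $\pi:X\to Y$ be the blow-up of finitely many points, with exceptional divisor $E$, and let $0<T<\infty$. Assume:

- (a) $\alpha_T|_E$ is $dd^c$-exact;
- (b) $\{\alpha_T-\varepsilon R_E\}>0$ for some $\varepsilon>0$.

Then the flow performs the contraction $\pi$, with $T_1=T$ and
$$T_2=\sup\{t\ge T:\ \{\theta_t-\varepsilon R_E\}>0\text{ for some }\varepsilon>0\}>T.$$

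**Theorem B.** Let $\omega_0$ be any Hermitian metric on a compact complex surface, and let $T_*=\sup\{t:\alpha_t\text{ is big}\}$. There is a tower, with $k\ge0$ and $T_{k+1}=T_*$, whose contractions the flow performs. Moreover:

- If $X$ has nonnegative Kodaira dimension, then $T_*=\infty$. Whenever $T_*=\infty$, the surface $X_k$ is minimal.
- If $\omega_0$ is Gauduchon, the volume is positive and continuous on $[0,T_*)$, and it tends to zero at $T_*$ if $T_*<\infty$.

Condition $(*)$ implies (a) and (b). The next result shows that (a) and (b) cannot be weakened, and that the point singularities of the continued flow cannot be avoided.

**Proposition C.** Let $\pi$ and $E$ be as in Theorem A.

1. Conditions (a) and (b) hold if and only if the flow exists on $[0,T)$, converges smoothly on $X\setminus E$ to a Hermitian metric, and $\omega_t|_E\to0$ as currents.
2. Assume (a) and (b). If $(*)$ holds, our continuation agrees with Tô's for $t$ slightly larger than $T$. If $(*)$ fails, no $\omega_t$ with $T<t<T_2$ extends to a smooth Hermitian metric on $Y$.
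3. Assume (a), (b), and $d\omega_0(\xi,\bar\xi,\cdot)\neq0$ for some $\xi\in T^{1,0}E$ lying over $y\in Y$. Then, in coordinates $z$ centred at $y$,
$$\limsup_{z\to0}|z|\,|\omega_t|_{\rm Euc}>0\qquad(T\le t<T_2).$$
Such metrics $\omega_0$ are open and dense among those satisfying (a) and (b).

Thus Theorem B proves the Tosatti–Weinkove conjecture for every Gauduchon metric, with the necessary amendment that the continued metric may be singular at the blown-down points. We make no claim about positive-dimensional centres or about the limit at $T_*$.

The main steps are Proposition 4.2, a Hölder estimate whose reference form need not be closed, semipositive or a pullback, and Section 5, which makes that estimate uniform across singular times.

## 2. Set-up

We use the following known results.

- **Existence** [TW15, Theorem 1.2]. The smooth flow from a Hermitian metric $\omega'$ exists exactly as long as $\{\omega'-t\,\mathrm{Ric}(\omega')\}>0$.
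- **Local estimates** [ShW, Corollary 1.2]. Suppose a Chern–Ricci flow on a ball starts at $\omega_0$ and satisfies $M^{-1}\omega_0\le\omega_t\le M\omega_0$. Then on a smaller ball, for $t\ge\varepsilon>0$, all its derivatives are bounded in terms of $M$, $\varepsilon$, $\omega_0$ and the ball.
- **Regularization** [De]. If $\psi$ is quasi-psh and $\theta+dd^c\psi\ge\delta\omega_0$, there is $\psi'\ge\psi$ with $\theta+dd^c\psi'\ge\frac\delta2\omega_0$. It is smooth off its poles and locally equals $c\log\sum|g_j|^2+O(1)$ with $g_j$ holomorphic.

Iterating the standard construction of metrics on a blow-up gives an effective divisor $D_i$ with support $Z_i$, and a Hermitian metric $\omega_{X_i}$, such that $\{p_i^*\omega_{X_i}-R_{D_i}\}>0$. We take $D_0=0$ and $D_1=F_1$. Put $\sigma_i=\exp\ell_{Z_i}\le1$, so $\sigma_0=1$.

Sections 3–6 prove the following statement.

**Theorem 2.1.** Suppose that for every $i$ and every $t\in[T_i,T_{i+1})$:

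- (H1) for some $f\in C^\infty(X)$, the form $\theta_t+dd^cf$ pulls back to zero on each component of $Z_i$;
- (H2) $\{\theta_t-\eta R_{D_i}\}>0$ for all small $\eta>0$.

Then the flow performs the contractions.

By (H2), for $t'\in[T_i,T_{i+1})$ and small $\eta>0$ there are $f\in C^\infty(X)$ and $\delta>0$ such that
$$\psi:=\ell_{N_{t'}}+\eta\ell_{D_i}+f\le0,\qquad \alpha_{t'}+dd^c\psi\ge\delta\omega_0\quad\text{on }X\setminus Z_i.\tag{2}$$

## 3. Construction and uniqueness

Write $\square=\partial_t-\operatorname{tr}_\omega dd^c$. The next lemma is a variant of the usual second-order calculation [GL, TW15]. Using $\log(1+u)$ in place of $\log u$ absorbs the gradient term caused by torsion.

**Lemma 3.1.** Let $\omega$ solve the Chern–Ricci flow, with any initial metric. Put $u=\operatorname{tr}_{\omega_0}\omega$ and $L=1+|d\omega|^2+|\nabla d\omega|$, using the norms and connection of $\omega_0$. Then
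$$\square\log(1+u)\le C\Big(1+\frac L{1+u}\Big)\operatorname{tr}_\omega\omega_0,\qquad C=C(X,\omega_0).$$

*Proof.* By [GL, Lemma 2.1], choose coordinates at a point with $(g_0)_{a\bar b}=\delta_{ab}$, $\partial_b(g_0)_{a\bar a}=0$ and $g_{a\bar b}=\lambda_a\delta_{ab}$. By the definition of $L$,
$$\partial_ag_{b\bar c}=\partial_bg_{a\bar c}+O(\sqrt L),\qquad \partial_a\partial_{\bar a}g_{b\bar b}=\partial_b\partial_{\bar b}g_{a\bar a}+O(L).$$
We have
$$\dot u=\sum_{a,b}\frac{\partial_b\partial_{\bar b}g_{a\bar a}}{\lambda_a}-\sum_{a,b,c}\frac{|\partial_bg_{a\bar c}|^2}{\lambda_a\lambda_c},\qquad 
\partial_a\partial_{\bar a}u\ge\sum_b\partial_a\partial_{\bar a}g_{b\bar b}-C\sum_{b\ne c}|\partial_ag_{b\bar c}|-Cu .$$
Apply $C|x|\le|x|^2/\lambda_c+C^2\lambda_c$ to the terms with $b\neq c$. This gives
$$\square u\le-P+C(u+L)\operatorname{tr}_\omega\omega_0,\qquad P=\sum_{a,b}\frac{|\partial_bg_{a\bar b}|^2}{\lambda_a\lambda_b}.$$
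Also $\partial_au=\sum_b\partial_bg_{a\bar b}+O(\sqrt L)$. Cauchy–Schwarz with the $n+1$ weights $\lambda_1,\dots,\lambda_n,1$ gives
$$|\partial u|_\omega^2\le(1+u)(P+CL\operatorname{tr}_\omega\omega_0).$$
Insert both bounds into $\square\log(1+u)=\frac{\square u}{1+u}+\frac{|\partial u|^2_\omega}{(1+u)^2}$. ∎

**Proposition 3.2.** Equation (1) has a solution $\Phi$ that is smooth on every $[0,T_{i+1})\times(X\setminus Z_i)$. For each finite $S\in(T_i,T_{i+1}]$ there are $C,A>0$ such that, on $(0,S)\times(X\setminus Z_i)$,
$$\dot\Phi\le C,\qquad\ddot\Phi\le n/t,\qquad \operatorname{tr}_{\omega_0}\omega_t\le C\sigma_i^{-2}e^{-A\dot\Phi}.\tag{3}$$
For each $t'\in[T_i,T_{i+1})$, with constants depending on $t'$,
$$\dot\Phi\ge C\log\sigma_i-C\quad\text{on }[0,t']\times(X\setminus Z_i),\tag{4}$$
$$\varphi_{t'}\ge\eta\log\sigma_i-C_\eta\quad\text{for every }\eta>0.\tag{5}$$

*Proof.* We enlarge $\omega_0$ conformally near $Z_i$ to postpone the singularities. Conformal approximation is used for noncompact flows in [LT]. The maximum principle quantities below go back to Tian and Zhang [TZ].

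*Approximation.* Fix $i$ and $S$, and choose $K>0$ with $\alpha_t+K\omega_0>0$ on $[0,S]$. Let $\zeta$ be a cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $0<\varepsilon<1/2$, set
$$\omega_0^\varepsilon=(1+K\zeta(\sigma_i/\varepsilon))\,\omega_0,\qquad\alpha^\varepsilon_t=\omega_0^\varepsilon-t\,\mathrm{Ric}(\omega_0).$$
Given $t'\in[T_i,S)$, take $\psi$ from (2). Let $b$ be a smooth convex function, constant near $-\infty$, with $0\le b'\le1$ and $b'(\psi)=1$ on $\{\sigma_i\ge\varepsilon\}$. Then $b(\psi)$ is smooth on $X$ and
$$\alpha_{t'}^\varepsilon+dd^cb(\psi)\ge b'\delta\omega_0+(1-b')(\alpha_{t'}+K\omega_0)>0.$$
So the flow $\omega^\varepsilon$ from $\omega^\varepsilon_0$ is smooth on $[0,S)\times X$. Its potential $\Phi^\varepsilon$ solves (1) with $\alpha_t^\varepsilon$ in place of $\alpha_t$.

*Estimates.* We drop the superscript on $\Phi^\varepsilon$ and $\omega^\varepsilon$. All constants are independent of $\varepsilon$.

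The maximum principle gives $\Phi\le Ct$. The function $H=t\dot\Phi-\Phi-nt$ satisfies
$$\square H=-\operatorname{tr}_\omega\omega_0^\varepsilon\le-\operatorname{tr}_\omega\omega_0.$$
Hence $H\le0$ and $\dot\Phi\le C$. From $\square\ddot\Phi=-|\dot\omega|^2_\omega\le-\ddot\Phi^2/n$ we get $\ddot\Phi\le n/t$.

The function $G=(t'-t)\dot\Phi+\Phi+nt-\psi$ is nonnegative at $t=0$ and tends to $+\infty$ along $Z_i$. It satisfies $\square G=\operatorname{tr}_\omega(\alpha^\varepsilon_{t'}+dd^c\psi)>0$. Therefore $G\ge0$. Setting $t=t'$ gives (5). Using a slightly larger $t'$ gives (4).

Since $d\omega=d\omega_0^\varepsilon$, we have $L\le C\sigma_i^{-2}$ in Lemma 3.1. Consider
$$Q=\log(1+u)+2\log\sigma_i+A'H.$$
It is bounded above at $t=0$ and tends to $-\infty$ along $Z_i$. Where $Q>0$ we have $1+u>\sigma_i^{-2}$, so $\square Q\le(C-A')\operatorname{tr}_\omega\omega_0<0$ for large $A'$. Hence $Q\le C$. As $-H\le C-S\dot\Phi$, this gives the last inequality in (3).

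*The limit.* On compact subsets of $[0,S)\times(X\setminus Z_i)$, the metrics $\omega^\varepsilon$ are now uniformly equivalent to $\omega_0$, and $\omega_0^\varepsilon=\omega_0$ for small $\varepsilon$. By the local estimates, a subsequence of $\Phi^\varepsilon$ converges locally uniformly, and smoothly for $t>0$. The limit solves (1) and satisfies (3)–(5) for times below $S$.

*Compatibility.* Let $\Psi$ be any such limit, possibly for other $i$ and $S$. For $\lambda>1$, the function $\lambda\Phi^\varepsilon_{t/\lambda}+nt\log\lambda$ solves (1) with reference form
$$\lambda\omega_0^\varepsilon-t\,\mathrm{Ric}(\omega_0)\ge\alpha_t+(\lambda-1)\omega_0.$$
For small $\eta>0$, $\Psi+\eta\log\sigma_k$ is a subsolution of that equation which tends to $-\infty$ along $Z_k$. Apply the maximum principle, let $\eta\to0$, and then let $\lambda\to1$. This gives $\Psi\le\Phi^\varepsilon$.

By symmetry, any two limits agree on their common domain, so they patch together. For $i=0$ the limit is the original smooth flow, which gives smoothness at $t=0$. ∎

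**Lemma 3.3.** Let $T_i<t'<T_{i+1}$. Let $\Psi,\Psi'$ be continuous on $[T_i,t']\times(X\setminus Z_i)$ and solve the equation in (1) smoothly for $t>T_i$. If they agree at $T_i$ and both equal $\ell_{N_t}+O(1)$, then $\Psi=\Psi'$.

*Proof.* Take the functions (2) for the times $T_i$ and $t'$, with the same $\eta$. Let $\psi_t$ be their linear interpolation. Since $N_t$ increases, $\dot\psi_t\le C$. So for large $C'$, the function $\underline\psi=\psi_t-C'(1+t)$ is a subsolution lying below $\Psi'$ at time $T_i$.

By concavity of $\log\det$, $(1-\lambda)\Psi+\lambda\underline\psi$ is a subsolution for $0<\lambda<1$. Its difference with $\Psi'$ tends to $-\infty$ along $Z_i$, so it is at most $\Psi'$. Let $\lambda\to0$, and then exchange $\Psi$ and $\Psi'$. ∎

## 4. A Hölder estimate at a fixed time

Fix $i$ and write $Z,\Sigma,D,\sigma,p$ without the index. Call a smooth real $(1,1)$-form on $X$ *$Z$-null* if it pulls back to zero on every component of $Z$.

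For $y\in\Sigma$, take a coordinate ball $B=\{|z|<1\}\subset X_i$ centred at $y$, relatively compact in a chart that contains no other point of $\Sigma$. Put $\mu=\min_{\Gamma\subset Z}|s_\Gamma|$, which is comparable to the distance to $Z$. On $p^{-1}(B)$, both $z\circ p$ and the Jacobian of $p$ vanish exactly along $Z$. By the Nullstellensatz, there are $c,C>0$ with
$$C^{-1}|z|\le\mu\le C|z|^{c},\qquad\omega_0\le C|z|^{-C}\omega_{\rm Euc}\quad\text{on }B\setminus\{0\}.\tag{6}$$

**Lemma 4.1.** There are $\nu,C>0$ and a smooth strictly psh function $\chi$ on $B\setminus\{0\}$ such that
$$C\log|z|-C\le\chi\le C^{-1}\log|z|,\qquad\omega_0^n\le C|z|^{n\nu}(dd^c\chi)^n,$$
and $\pm\beta\le C\|\beta\|_{C^1(X)}|z|^\nu\,dd^c\chi$ for every $Z$-null form $\beta$.

*Proof.* By the choice of $D$, there are a smooth $f$ and a constant $K_1$ with $dd^c(\ell_D+f+K_1|z|^2)\ge c\,\omega_0$ on $B\setminus\{0\}$. Set
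$$\chi=\sum_{\Gamma\subset Z}|s_\Gamma|^{1/2}+K_2(\ell_D+f+K_1|z|^2)-K_3 .$$
For large $K_2$,
$$dd^c\chi\ge\omega_0+\tfrac1{16}\mu^{1/2}\sum_\Gamma\sqrt{-1}\,\partial\ell_\Gamma\wedge\bar\partial\ell_\Gamma .\tag{7}$$
For large $K_3$, the two-sided bound on $\chi$ follows from (6). Since $1+|\partial\ell_\Gamma|^2_{\omega_0}\ge c|s_\Gamma|^{-2}$, inequality (7) gives $(dd^c\chi)^n\ge c\mu^{-3/2}\omega_0^n$.

In a chart of $X$ where $Z=\{w_1\cdots w_l=0\}$, consider the fields
$$w_1\partial_1,\dots,w_l\partial_l,\ \partial_{l+1},\dots,\partial_n.$$
They are orthonormal for a metric uniformly equivalent to $\omega_{\log}=\omega_0+\sum\sqrt{-1}\,\partial\ell_\Gamma\wedge\bar\partial\ell_\Gamma$. They are also tangent to every component of $Z$. So for any two of them, the smooth function $\beta(V,\bar W)$ vanishes on $Z$. Therefore
$$\pm\beta\le C\|\beta\|_{C^1}\,\mu\,\omega_{\log}\le C\|\beta\|_{C^1}\,\mu^{1/2}dd^c\chi.$$
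Now apply (6). ∎

**Proposition 4.2.** Given $M,m>0$, there are $C,\gamma>0$ with the following property. Let $\beta$ be $Z$-null with $\|\beta\|_{C^1}\le M$. Let $v\in C^\infty(X\setminus Z)$ and $\Lambda\ge1$ satisfy
$$\omega:=\beta+dd^cv>0,\qquad\omega^n\le M\omega_0^n,\qquad|v|+\operatorname{tr}_{\omega_0}\omega\le\Lambda\sigma^{-m}.$$
Suppose that $v-\eta\log\sigma$ is bounded below for every $\eta>0$. Then $v$ extends continuously to $X_i$, and $\|v\|_{C^\gamma(X_i)}\le C\Lambda$.

The point is that $C$ and $\gamma$ depend neither on $\Lambda$ nor on the lower bounds for $v-\eta\log\sigma$.

*Proof.* The interior gradient estimate for the linear operator $\operatorname{tr}_{\omega_0}dd^c$ proves the claim away from $\Sigma$. Applied on balls of radius comparable to $\mu$ and combined with (6), it gives
$$|dv|_{\rm Euc}\le C\Lambda|z|^{-q}\quad\text{on }B\setminus\{0\},\qquad q=q(m)\ge1.$$

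We compare $v$ with its translates, as in the classical argument of [BT]. Let $h\in\mathbb C^n$ with $0<|h|\le h_0:=16^{-q}$, and put $r=|h|^{1/(2q)}$. Then $4|h|\le r\le1/4$, and
$$|v(z+h)-v(z)|\le C\Lambda|h|^{1/2}\qquad(r\le|z|\le1/2).\tag{8}$$
By Lemma 4.1, we can take $\kappa=C_1r^\nu$ so that
$$\pm\beta\le\kappa\,dd^c\chi,\qquad M\omega_0^n<(\kappa\,dd^c\chi)^n\qquad(0<|z|<2r).\tag{9}$$
Then $v+\kappa\chi$ is psh on this punctured ball. Since $n\ge2$, it extends across the origin, and in particular is bounded above near it.

On $\{|z|\le r\}\setminus\{0,-h\}$, consider
$$Q(z)=v(z+h)-v(z)+2\kappa\chi(z+h)+2\kappa\chi(z).$$
It tends to $-\infty$ at $-h$, by the upper bound just noted. It tends to $-\infty$ at $0$, by the assumed lower bounds on $v$. So it attains its maximum.

At an interior maximum we would have $dd^cv(z)\ge2\kappa\,dd^c\chi(z)$, because $(v+2\kappa\chi)(\cdot+h)$ is psh. Then $\omega\ge\kappa\,dd^c\chi$ at that point. By (9), this contradicts $\omega^n\le M\omega_0^n$.

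The maximum is therefore on $|z|=r$, and (8) gives $Q\le C\Lambda|h|^{1/2}$. If $|z|\le r$ and $|z|,|z+h|\ge|h|$, it follows that
$$v(z+h)-v(z)\le C\Lambda|h|^{1/2}+C|h|^{\nu/(2q)}\big|\log|h|\big|.$$
Put $\gamma=\min(1/2,\nu/(4q))$. Together with (8), we have shown that for $0<|z|,|z'|\le1/2$,
$$|v(z)-v(z')|\le C\Lambda|z-z'|^\gamma\quad\text{whenever }|z-z'|\le\min(|z|,|z'|,h_0).\tag{10}$$

Any two points of a shell $\{s/2\le|z|\le s\}$, $s\le 1/2$, are joined within it by a bounded number of steps of length at most $h_0s$. So $v$ oscillates by at most $C\Lambda s^\gamma$ on the shell. Summing over dyadic shells shows that $v$ has a limit $v(0)$ and that $|v(z)-v(0)|\le C\Lambda|z|^\gamma$. This handles the pairs not covered by (10). ∎

## 5. Uniformity across the singular times

On $[T_i,T_{i+1})$ the form $\theta_t$ is affine in $t$. Using (H1) at two times, choose $f_t\in C^\infty(X)$ affine in $t$ such that $\beta_t=\theta_t+dd^cf_t$ is $Z_i$-null. Then
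$$\omega_t=\beta_t+dd^cv_t,\qquad v_t=\varphi_t-f_t .$$

**Step 1: the interval $[T_i,t']$, where $t'<T_{i+1}$.** By (3)–(5), Proposition 4.2 applies to $v_t$ with $M,m,\Lambda$ independent of $t$. So $v_t$ is uniformly Hölder on $X_i$. Since $p_i$ is Lipschitz, $\varphi_t$ is uniformly Hölder on $X$. As $\varphi_t$ is continuous, the inequality $\theta_t+dd^c\varphi_t\ge0$ extends across $Z_i$.

**Step 2: times just before $T=T_{i+1}$, where $i<k$.** Put $t_0=(T_i+T)/2$, and let $\tau=T-t>0$ be small. Step 1 for the index $i+1$ shows that $\varphi_T\in C^\gamma(X)$ for some $\gamma\in(0,1)$.

On $[t_0,T]\times(X\setminus Z_{i+1})$, the function $\varphi$ is smooth and
$$\dot\varphi=\dot\Phi-(n-1)\sum_{j\le i}\ell_{F_j}\ge\dot\Phi,\qquad\ddot\varphi\le C.\tag{11}$$
Estimate (4) for the index $i+1$ therefore gives
$$\varphi_t\le\varphi_T+C\tau(1-\log\sigma_{i+1}).$$

We remove the pole by averaging. Cover $X$ by finitely many charts in which $Z_{i+1}$ is a union of coordinate hyperplanes. The mean of $\log|w|$ over any circle of radius $r$ in $\mathbb C$ is at least $\log r$. Since $dd^c\varphi_t\ge-C\omega_0$, the sub-mean value inequality on the torus of polyradius $(r,\dots,r)$ centred at $x$ gives
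$$\varphi_t(x)\le\varphi_T(x)+Cr^\gamma+C\tau|\log r|.$$
Taking $r=\tau^{1/\gamma}$ yields $\varphi_t\le\varphi_T+C\tau|\log\tau|$ on all of $X$.

Now use $\ddot\varphi\le C$ twice. Comparison with the chord between the bounded functions $\varphi_{t_0}$ and $\varphi_T$ gives $\varphi_t\ge\varphi_T-C\tau$. Comparison with the tangent line at $t$ gives $\dot\varphi_t\ge(\varphi_T-\varphi_t)/\tau-C\tau$. Hence
$$|\varphi_t-\varphi_T|\le C\tau|\log\tau|,\qquad\dot\varphi_t\ge C\log\tau.\tag{12}$$

By (11) and continuity, $\dot\Phi_t\ge C\log\tau+C\log\sigma_i$ on $X\setminus Z_i$. Estimate (3) with $S=T$ now gives
$$\operatorname{tr}_{\omega_0}\omega_t\le C\tau^{-a}\sigma_i^{-m}$$
for fixed $a,m>0$. Apply Proposition 4.2 with $\Lambda=C\tau^{-a}$. It yields $\|\varphi_t\|_{C^{\gamma'}(X)}\le C\tau^{-a}$, with $\gamma'$ independent of $t$.

Combining this with (12), for $\delta=d_0(x,x')\le1$ we obtain
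$$|\varphi_t(x)-\varphi_t(x')|\le C\min\big(\tau^{-a}\delta^{\gamma'},\ \delta^\gamma+\tau^{1/2}\big).$$
If $\tau^a\ge\delta^{\gamma'/2}$, the first entry is at most $\delta^{\gamma'/2}$. Otherwise the second is at most $\delta^\gamma+\delta^{\gamma'/(4a)}$. This is a Hölder bound independent of $t$.

Steps 1 and 2 show that for every $S<T_{k+1}$ there are $C>0$ and $\gamma\in(0,1)$ with
$$\sup_{0\le t\le S}\|\varphi_t\|_{C^\gamma(X)}\le C.\tag{13}$$
With Proposition 3.2 and Lemma 3.3, this proves statement 1 of the Definition.

## 6. The distance functions

**Statement 2.** We follow Y. Li's argument [Li, §4.1]. Let $t\in[T_i,T_{i+1})$ with $t\le S$. In a chart, pair the positive current $\theta_t+dd^c\varphi_t$ with a cutoff times $\omega_{\rm Euc}^{n-1}$ and integrate by parts. By (13),
$$\int_{B_r\setminus Z_i}\operatorname{tr}_{\omega_0}\omega_t\ \omega_0^n\le Cr^{2n-2+\gamma}$$
for all small balls $B_r\subset X$.

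For $x\notin Z_i$, the function $\rho=d_t(x,\cdot)$ is locally Lipschitz off $Z_i$, with $|d\rho|^2_{\omega_0}\le C\operatorname{tr}_{\omega_0}\omega_t$. Almost every real coordinate line misses $Z_i$, so the truncations $\min(\rho,j)$ lie in $W^{1,2}(X)$. Morrey's Dirichlet growth theorem bounds their $C^{\gamma/2}$ seminorms uniformly. Hence $d_t\le Cd_0^{\gamma/2}$.

**Statement 3.** Near a smooth point of $Z_i$, choose coordinates $(w_1,w')$ with $Z_i=\{w_1=0\}$, and let $P_c=\{w_1=c\}$. On $P_0$, the form $\beta_t$ pulls back to zero, and the continuous function $v_t$ is constant by Step 1. So the positive forms $\omega_t|_{P_c}$ tend weakly to zero as $c\to0$. Their traces therefore tend to zero in $L^1_{\rm loc}$.

It follows that $\nabla_{w'}\rho(c,\cdot)\to0$ in $L^2_{\rm loc}$. Since $\rho(c,\cdot)\to\rho(0,\cdot)$ uniformly, $\rho(0,\cdot)$ is constant. The fibres of $p_i$ are connected, so $\rho$ is constant on each of them. Thus $d_t$ descends to a continuous pseudodistance on $X_i$.

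A path between two distinct points must cross a compact coordinate shell disjoint from $\Sigma_i$, on which $\omega_t$ is a smooth metric. So $d_t$ is a distance. The identity map $X_i\to(X_i,d_t)$ is a continuous bijection from a compact space to a Hausdorff space, hence a homeomorphism.

**Statement 4.** Let $t_j\to t\in[T_i,T_{i+1})$. Then $\omega_{t_j}\to\omega_t$ locally uniformly on $X\setminus Z_i$. By equicontinuity, it suffices to prove $d_{t_j}(x,x')\to d_t(x,x')$ for $x,x'\notin Z_i$. Testing on a fixed path gives $\limsup d_{t_j}(x,x')\le d_t(x,x')$.

For the reverse inequality, fix $\varepsilon>0$. Choose disjoint closed coordinate balls about the points $y\in\Sigma_i$, of $d_t$-diameter less than $\varepsilon$ and missing $x,x'$. Let $V_y\subset X$ be their preimages. For large $j$ we have $\omega_t\le(1+\varepsilon)^2\omega_{t_j}$ outside the interiors of the $V_y$.

Given a path from $x$ to $x'$, follow it until it first meets some $V_y$, jump to its last point in that $V_y$, and repeat. There are at most $|\Sigma_i|$ jumps, so
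$$d_t(x,x')\le(1+\varepsilon)\,d_{t_j}(x,x')+|\Sigma_i|\,\varepsilon .$$
This proves continuity. The Gromov–Hausdorff distance between the spaces at times $s$ and $t$ is at most $\frac12\sup|d_s-d_t|$. Theorem 2.1 is proved. ∎

## 7. Proofs of Theorems A and B

It remains to verify (H1) and (H2). We use gluing arguments in the style of Demailly and Păun [DP], which do not require closed forms.

Suppose $\theta+dd^c\psi>0$ on a punctured neighbourhood of a point at which $\psi\to-\infty$. Near that point, replace $\psi$ by its regularized maximum with $K|z|^2-K'$, where $K'\gg K\gg1$. This removes the pole and preserves positivity. We call this *filling* the pole.

**Lemma 7.1.** Let $W$ be a reduced divisor. Suppose that:

- some $\psi\in C^\infty(X\setminus W)$ tends to $-\infty$ along $W$ and satisfies $\theta+dd^c\psi>0$;
- for some $f\in C^\infty(X)$, the form $\theta+dd^cf$ is positive near $W_{\rm sing}$ and positive on $TW_{\rm reg}$.

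Then $\{\theta\}>0$.

*Proof.* Along $W$, the form $dd^c|s_W|^2$ is semipositive, with kernel $TW$ at regular points. So $\theta+dd^c(f+K|s_W|^2)>0$ near $W$ for large $K$. Take the regularized maximum of $\psi$ and $f+K|s_W|^2-K'$, with $K'$ large. ∎

The first hypothesis holds whenever $\{\theta-R_G\}>0$ for an effective $G$ with support $W$: take $\psi=\ell_G$ plus a suitable smooth function.

**Proof of Theorem A.** Openness gives $T_2>T$. For $t\ge T$, the form $\dot\theta_t$ is a curvature form of $K_X-(n-1)E=\pi^*K_Y$, which is trivial on $E$. By (a), $\theta_t|_E$ is $dd^c$-exact. This gives (H1).

For $t\in[T,T_2)$, convexity gives $\{\theta_t-\varepsilon R_E\}>0$ for some $\varepsilon>0$. Let $0<\eta<\varepsilon$. Since $\mathcal O(-E)|_E$ is positive, Lemma 7.1 applies to $\theta_t-\eta R_E$ with $G=(\varepsilon-\eta)E$. This gives (H2) for $i=1$.

For $t<T$, write
$$\alpha_t=\tfrac tT(\alpha_T-\eta R_E)+\big[(1-\tfrac tT)\omega_0+\tfrac tT\eta R_E\big].$$
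The bracket is positive for small $\eta$, so $\{\alpha_t\}>0$. This is (H2) for $i=0$, and Theorem 2.1 applies. ∎

Now let $n=2$. Write $\theta\cdot\Gamma=\frac1{2\pi}\int_\Gamma\theta$, so that $R_G\cdot\Gamma=G\cdot\Gamma$.

**Lemma 7.2.** Let $\theta$ be big. Then $\{\theta-R_G\}>0$ for some effective $\mathbb R$-divisor $G$. If also $\theta\cdot\Gamma>0$ for all irreducible curves $\Gamma$, then $\{\theta\}>0$.

*Proof.* By regularization, take $\psi$ with analytic singularities and $\theta+dd^c\psi\ge\delta\omega_0$. Let $G$ be the divisorial part of its poles. Then $\psi-\ell_G$ extends to a quasi-psh function that is locally bounded off a finite set, and
$$\theta-R_G+dd^c(\psi-\ell_G)\ge\delta\omega_0.$$
Regularize again and fill the finitely many poles. This proves the first claim.

Let $W=\operatorname{supp}G$. On each component of its normalization, $\theta$ has positive integral. So there is a smooth $f$ on the normalization with $\theta+dd^cf>0$. Regard $f$ as a bounded function on $W_{\rm reg}$.

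Near each singular point of $W$, add a small multiple of a cut-off $\log|z|^2$, and then fill the pole. The result equals $K|z|^2-K'$ near each singular point. It therefore extends to a smooth function on $X$ satisfying the second hypothesis of Lemma 7.1. ∎

**Proof of Theorem B.** Bigness is an open convex condition, so for $t\ge0$ the form $\alpha_t$ is big exactly when $t<T_*$. We construct the tower inductively.

Suppose $X_i$ and $T_i<T_*$ have been constructed. For $t\ge T_i$, define $N_t$ and $\theta_t$ using the first $i$ contractions. Since $K_X=p_i^*K_{X_i}+\sum_{j\le i}F_j$,
$$\theta_t\cdot\Gamma=\theta_{T_i}\cdot\Gamma+(t-T_i)\,p_i^*K_{X_i}\cdot\Gamma.\tag{14}$$
The induction hypothesis is that the following property holds at $t=T_i$:

$(P_t)$: $\theta_t\cdot\Gamma=0$ for the components $\Gamma$ of $Z_i$, and $\theta_t\cdot\Gamma>0$ for all other irreducible curves.

This is clear for $i=0$. By (14), its first half holds for all $t\ge T_i$.

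*The forms $\theta_t$ remain big.* Let $t\in[T_i,T_*)$. Apply Lemma 7.2 to $\alpha_t$ and subtract $N_t$ from the resulting divisor. We obtain $G=G_+-G_-$ with $\{\theta_t-R_G\}>0$, where $G_\pm$ are effective without common components and $G_-$ is supported on $Z_i$.

For $\Gamma\subset Z_i$ we have $G\cdot\Gamma<\theta_t\cdot\Gamma=0$. Hence $0\ge G\cdot G_-\ge-G_-^2$. The intersection form on $Z_i$ is negative definite, so $G_-=0$.

Consequently, every form sufficiently close to $\theta_t$ is big and has positive degree on every curve outside $\operatorname{supp}G$. Only finitely many curves remain to be checked, so $(P_t)$ is an open condition on $t\in[T_i,T_*)$.

*The hypotheses of Theorem 2.1.* Assume $(P_t)$. We have $D_i\cdot\Gamma<0$ for $\Gamma\subset Z_i$. So for small $\eta>0$, the form $\theta_t-\eta R_{D_i}$ is big and has positive degree on all curves. Lemma 7.2 gives (H2).

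On each component of $Z_i$, the form $\theta_t$ is $dd^c$-exact. The dual graph of $Z_i$ is a forest, so we can add constants to the potentials to make them agree at the nodes. They then extend smoothly to $X$, which gives (H1).

*The next contraction.* Let $T_{i+1}\in(T_i,T_*]$ be maximal such that $(P_t)$ holds on $[T_i,T_{i+1})$. If $T_{i+1}=T_*$, stop. Otherwise put $T=T_{i+1}$. Then $\theta_T$ has nonnegative degree on all curves. The set $\mathcal C$ of irreducible curves of degree zero strictly contains the set of components of $Z_i$.

Take $G$ as above for $t=T$. Each $\Gamma\in\mathcal C$ satisfies $G\cdot\Gamma<0$, so it occurs in $G$ with a coefficient $g_\Gamma>0$. Thus $\mathcal C$ is finite, and $G'=\sum_{\mathcal C}g_\Gamma\Gamma$ satisfies $G'\cdot\Gamma<0$ for all $\Gamma\in\mathcal C$. The identity
$$\Big(\sum x_\Gamma g_\Gamma\Gamma\Big)^2=\sum x_\Gamma^2g_\Gamma\,G'\cdot\Gamma-\sum_{\{\Gamma,\Gamma'\}}(x_\Gamma-x_{\Gamma'})^2g_\Gamma g_{\Gamma'}\,\Gamma\cdot\Gamma'$$
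shows that the intersection form on $\mathcal C$ is negative definite.

Consider the curves $p_i(\Gamma)$ with $\Gamma\in\mathcal C$ and $\Gamma\not\subset Z_i$. Their total transforms are supported on $\mathcal C$, so their intersection matrix is also negative definite. By (14), $K_{X_i}\cdot p_i(\Gamma)<0$. By adjunction they are $(-1)$-curves, and negative definiteness makes them disjoint.

Contract them to obtain $X_{i+1}$. Then $(P_T)$ holds for the index $i+1$. The second Betti number drops at each step, so the process terminates, and Theorem 2.1 applies.

*The case $T_*=\infty$.* A nonzero pluricanonical section makes every $\alpha_t$ big. If $T_*=\infty$, then (14) shows that $K_{X_k}$ has nonnegative degree on all curves. So $X_k$ is minimal.

*The Gauduchon case.* Suppose $dd^c\omega_0=0$. Since $\varphi_t$ is bounded, the Bedford–Taylor measure $(\theta_t+dd^c\varphi_t)^2$ does not charge $Z_i$. Stokes' theorem gives $\int_{X\setminus Z_i}\omega_t^2=\int_X\theta_t^2$, so the volume is positive and continuous in $t$.

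Assume that $T_*<\infty$ and that $\theta=\theta_{T_*}$ satisfies $\int\theta^2>0$. We use two known facts.

- For a $dd^c$-closed real $(1,1)$-form $a$ and a Gauduchon metric $\omega'$, one has $(\int a\wedge\omega')^2\ge\int a^2\int\omega'^2$ [Bu, Lemma 4].
- If $\int a\wedge\omega'\ge0$ for all Gauduchon $\omega'$, then $a+dd^c\psi\ge0$ for some quasi-psh $\psi$ [La, Lemme 3.3].

Choose $\delta>0$ with $\int(\theta-s\omega_0)^2>0$ for $0\le s\le\delta$. By the first fact, $\int(\theta-s\omega_0)\wedge\omega'$ never vanishes for these $s$. It is nonnegative at $s=0$, by passage to the limit $t\to T_*$. So it is positive at $s=\delta$. By the second fact, $\theta$ is big. Then $\alpha_{T_*}=\theta+R_{N_{T_*}}$ is big, a contradiction. ∎

## 8. Proof of Proposition C

**Part 1.** Assume (a) and (b). Theorem A gives smooth convergence off $E$. By (12), $\varphi_t\to\varphi_T$ uniformly. Hence $\omega_t|_E\to(\beta_T+dd^cv_T)|_E=0$, because $v_T$ is locally constant on $E$.

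Conversely, assume the stated convergence. Then $\alpha_T|_E$ is a weak limit of $dd^c$-exact forms. The $\partial\bar\partial$-lemma on $\mathbb P^{n-1}$ gives (a).

The limit $\Phi_T$ is smooth off $E$, and it is bounded above by the maximum principle. Let $\lambda$ be a sum of cut-off functions $\log|z|^2$ at the points of $\pi(E)$. For small $\varepsilon>0$, the function $\psi=\Phi_T+2\varepsilon\lambda-\varepsilon\ell_E$ tends to $-\infty$ along $E$, and
$$\alpha_T-\varepsilon R_E+dd^c\psi=\omega_T+2\varepsilon\,dd^c\lambda>0\quad\text{off }E.$$
Lemma 7.1 gives (b).

**Part 2.** Under $(*)$, Tô constructs a potential $\phi_t$ on $Y$, relative to a smooth volume form $\Omega_Y$. It is continuous up to $t=T$ and smooth afterwards, with $\pi^*\phi_T=\Phi_T-f$. The function
$$\pi^*\phi_t+f+(t-T)\log(\pi^*\Omega_Y/\omega_0^n)$$
solves the equation in (1) and equals $\ell_{N_t}+O(1)$. By Lemma 3.3 it is $\Phi_t$.

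Conversely, suppose $\omega_t$ is a smooth Hermitian metric on $Y$ for some $t\in(T,T_2)$. Put $\beta=\omega_t+(t-T)\mathrm{Ric}(\omega_t)$ and $f=\Phi_t-(t-T)\dot\Phi_t$. Then $\pi^*\beta=\alpha_T+dd^cf$ off $E$.

Since $\dot\Phi_t=(n-1)\ell_E+O(1)$, the function $f$ is bounded. So the equation holds across $E$, and $f$ is smooth by elliptic regularity. On $Y\setminus\pi(E)$, the form $\beta+dd^c(\Phi_T-f)=\omega_T$ is positive and has bounded potential. Adding $\varepsilon\lambda$ to this potential and filling the poles gives $\{\beta\}>0$. Hence $(*)$ holds.

**Part 3.** Use coordinates $w_1=z_1$, $w_j=z_j/z_1$ near the base point of $\xi$. The dilation $\delta_r(z)=rz$ becomes $(w_1,w')\mapsto(rw_1,w')$.

By (a), $\omega_0|_E$ is closed. Therefore $r^{-1}\delta_r^*d\omega_0$ converges locally uniformly as $r\to0$. For $j,l\ge2$, the coefficients of $dw_1\wedge dw_j\wedge d\bar w_l$ in the limit are those of $d\omega_0$ at $(0,w')$. By hypothesis they are not all zero.

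If $|\omega_t|_{\rm Euc}=o(1/|z|)$, then $r^{-1}\delta_r^*\omega_t\to0$ locally uniformly off $E$. Its exterior derivative then tends weakly to zero. This contradicts $d\omega_t=d\omega_0$.

The condition on $d\omega_0$ is clearly open. If it fails, add to $\omega_0$ a small multiple of a cut-off $\operatorname{Re}(w_1)\sqrt{-1}\,dw_2\wedge d\bar w_2$. This preserves (a) and (b) and makes the condition hold. ∎
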